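\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[authoryear,round]{natbib}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sV}{\mathsf V}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
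\title{Linear Functions Govern the Concentration\\ of Log-Concave Measures at Every Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Kannan--Lov\'asz--Simonovits (KLS) conjecture, now a theorem, says that under a log-concave measure no Lipschitz function has much larger variance than the worst linear function. We prove the same statement for every moment. If $X$ is log-concave, $f$ is $1$-Lipschitz and $p\ge1$, then
\[
 \|f(X)-\E f(X)\|_p\le C\sup_{|\theta|=1}\|\ip{\theta}{X-\E X}\|_p,
\]
with $C$ independent of $p$, of the dimension and of the law. Half-spaces are therefore extremal for concentration, up to a universal factor, at every level of probability. This is the bound that the Lata{\l}a--Wojtaszczyk conjecture predicts for Euclidean enlargements. It contains both the KLS bound, which we use as an input, and the logarithmic Sobolev inequality for subgaussian log-concave measures, which we do not use. The main step is a dimension-free contraction of relative entropy when a log-concave vector is observed through noise made of its own independent copies and a Gaussian.
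\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\R^n$ with log-concave law $\mu$. Its weak moments are
\[
 \sigma_p=\sigma_p(\mu)=\sup_{|\theta|=1}\|\ip{\theta}{X-\E X}\|_p,\qquad p\ge1.
\]
The largest centered $p$-th moment of a $1$-Lipschitz function is at least $\sigma_p$. We ask whether, conversely,
\begin{equation}\label{eq:question}
 \sup_{f\ 1\text{-Lipschitz}}\|f(X)-\E f(X)\|_p\le C\sigma_p
\end{equation}
with a universal constant. For $p=2$, this is equivalent to the conjecture of \citet{KLS}, by a theorem of \citet{Milman09}.

Geometrically, \eqref{eq:question} says that two sets of measure $e^{-p}$ cannot be much farther apart than two half-spaces of that measure. The KLS conjecture covers sets of constant measure. The full statement reduces all large deviation estimates for Lipschitz functions to estimates for one-dimensional marginals.

\subsection{Related Work and Progress}

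The KLS conjecture was proved by \citet{BK}, \citet{BKL} and \citet{SZ}. The first of these papers, which is our starting point, bounds the Poincar\'e constant of isotropic log-concave laws by $25$. A Poincar\'e inequality gives \eqref{eq:question} with $p\sigma_2$ in place of $\sigma_p$. This has the right order only when some marginal behaves like an exponential variable up to level $p$.

At the other extreme, \citet{Bizeul} conjectured that subgaussian marginals force a dimension-free logarithmic Sobolev inequality. This was proved by \citet{OpenAI}; see also \citet{LiZadik} for a different approach with dimension-dependent bounds. The result gives \eqref{eq:question} with $\sup_{q\ge1}\sigma_q\sqrt{p/q}$ in place of $\sigma_p$. That quantity involves all moments, and it is infinite as soon as one marginal is not subgaussian.

\citet{LW} conjectured an optimal concentration inequality for symmetric log-concave laws, in which sets are enlarged by the $L_p$-centroid body. The circumradius of this body is $\sigma_p$, so their conjecture implies \eqref{eq:question} for symmetric laws. They proved it for product measures and for uniform measures on $\ell_r$ balls. For general laws, bounds in terms of $\sigma_p$ have concerned norms. \citet{Paouris} bounded the moments of $|X|$ by $C(\E|X|+\sigma_p)$. Recently \citet{Zhang} extended this to every norm, with coefficient one in front of the mean. These two results concern uncentered moments and do not cover general Lipschitz functions.

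\subsection{Our Result and Proof Ingredients}

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that the following holds for every $n\ge1$, every log-concave $X\sim\mu$ in $\R^n$, and every $p\ge1$.
\begin{enumerate}
\item[(a)] Every $1$-Lipschitz $f:\R^n\to\R$ satisfies $\|f(X)-\E f(X)\|_p\le C\sigma_p$.
\item[(b)] Any two Borel sets with $\mu(A),\mu(B)\ge e^{-p}$ satisfy $\dist(A,B)\le C\sigma_p$.
\end{enumerate}
\end{theorem}

No symmetry or isotropy is assumed, so the theorem applies to every Hilbertian norm. It does not settle the Lata{\l}a--Wojtaszczyk conjecture for other norms. Below, $\mu^+$ denotes boundary measure and $\|\cdot\|_{\psi_\alpha}$ the usual Orlicz norm.

\begin{corollary}\label{cor:main}
Let $X\sim\mu$ be centered and log-concave, with a density. The following hold with universal constants.
\begin{enumerate}
\item[(i)] For $\alpha\ge1$ and $1$-Lipschitz $f$, we have $\|f(X)-\E f(X)\|_{\psi_\alpha}\le C\sup_{|\theta|=1}\|\ip\theta X\|_{\psi_\alpha}$.
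\item[(ii)] If $0<\mu(A)\le1/2$ and $p=\log(e/\mu(A))$, then $\mu^+(A)\ge c\,\mu(A)\,p/\sigma_p$.
\end{enumerate}
\end{corollary}

The cases $\alpha=1$ and $\alpha=2$ of (i) are equivalent to the KLS theorem and to the theorem of \citet{OpenAI}, respectively. The proof of Theorem~\ref{thm:main} rests on the following statement about relative entropy.

\begin{theorem}\label{thm:contraction}
There are universal constants $K\ge8$ and $s_0\ge144$ with the following property. Let $\mu$ be a centered, compactly supported log-concave law with a density and $\Cov\mu\preceq I$. Let $\delta_1,\dots,\delta_k>0$ satisfy $\sum_i\delta_i\le1/4$. For a law $\rho$, let $\mathcal T\rho$ be the law of
\begin{equation}\label{eq:channel}
 Y=\bigl(\delta_iX+X_i+\sqrt{s_0}\,G_i\bigr)_{i=1}^k,
\end{equation}
where $X\sim\rho$, the vectors $X_i\sim\mu$ and the standard Gaussians $G_i$ are all independent. Then
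\[
 H(\mathcal T\rho\,|\,\mathcal T\mu)\le(1-1/K)\,H(\rho\,|\,\mu).
\]
\end{theorem}

\textit{Choice of the noise:}
Gaussian noise alone cannot give such a contraction, because it does not hide an excursion far into an exponential tail. The copies $X_i$ hide these excursions, since their tails have the same shape as those of the signal and a larger scale.\vspace{0.1in}

\textit{An extremal counterexample:}
If Theorem~\ref{thm:contraction} fails, we take a law $\rho$ that violates it by the largest amount. Comparing $\rho$ with its conditional laws shows that $Y$ leaves unrevealed a fixed fraction of any information about $X$. We call this property stability. We then show that the relative score of a stable law, after Gaussian smoothing, is nearly a constant vector. The violation is thus due to a translation, which the vectors $X_i$ can imitate at a quarter of its entropy cost.\vspace{0.1in}

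\textit{Quantization across scales:}
Under the heat flow, the score can resist decay only in directions where the posterior covariance is large. We quantize this part of the score at every precision. By stability, a nontrivial quantizer must correlate with a Gaussian vector lying in those directions. It then moves the barycenter of the reference measure in many directions at a small entropy cost, which a volume bound forbids.\vspace{0.1in}

\textit{From contraction to concentration:}
Theorem~\ref{thm:contraction} reduces entropy under $\mu$ to entropy under the law of $X$ given $Y$. Localization bounds the latter using only the convexity contributed by the noise. One copy of the noise can be flat in some directions. Independent copies with weights $\delta_i=2^{-i-2}$ remove these directions at a geometric rate. This proves Theorem~\ref{thm:main} for laws that are subgaussian up to level $p$, and an entropy projection reduces the general case to that one.\vspace{0.1in}

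Several ideas come from earlier work. \citet{OpenAI} extracts an information inequality from an entropy extremizer and integrates information against $dt/t^2$. We use both devices, with a different extremal problem and without the tensor hierarchy of that paper. Information budgets and resampling of labels appear in \citet{Zhang}. The principle that gradients of low complexity lead to linear structure is due to \citet{Eldan}, and the reduction of entropy to posterior measures follows the scheme of \citet{ChenEldan}.

\subsection{Organization}

Section~\ref{sec:prelim} lists notation and known facts. Sections~\ref{sec:width} and~\ref{sec:quant} prove the volume bound and the quantization lemmas. Section~\ref{sec:stable} combines them into an estimate for stable laws, from which Section~\ref{sec:contraction} deduces Theorem~\ref{thm:contraction}. Section~\ref{sec:posterior} treats the posterior measures, and Section~\ref{sec:completion} proves Theorem~\ref{thm:main}. Two routine lemmas are proved in the appendices.

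\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and Definitions}

The letters $c,C$ denote positive universal constants. Single bars denote the Euclidean or Hilbert--Schmidt norm. For random vectors, $\|F\|^2=\E|F|^2$ and $\Cov(F,F')=\E\ip{F-\E F}{F'}$. We write $C_P$ for the Poincar\'e constant, $W_2$ for the quadratic Wasserstein distance, $H(\cdot|\cdot)$ for relative entropy and $I(\cdot\,;\cdot|\cdot)$ for conditional mutual information. For $\omega\ge0$, we set $\Ent_\pi\omega=\int\omega\log(\omega/\int\omega\,d\pi)\,d\pi$.

A variable $Z$ is \emph{generated from} $F$ if it is a function of $F$ and of fresh independent randomness. A vector $F$ is \emph{subgaussian} if $\E e^{\ip\theta F}\le e^{|\theta|^2/2}$ for all $\theta$. The entropy cost of a barycenter is the convex function
\[
 \Lambda^*_\nu(y)=\inf\{H(\pi|\nu):\pi\text{ has barycenter }y\}.
\]
For a smooth convex $\varphi$, we put $D_\varphi(x,v)=\varphi(x+v)-\varphi(x)-\ip{\nabla\varphi(x)}v$. We use freely the chain rule, data processing, and the Gibbs inequality $\int f\,d\pi\le H(\pi|\nu)+\log\int e^f d\nu$.

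\subsection{Known Inequalities}

\begin{enumerate}
\item[(P1)] A log-concave law with covariance at most $I$ has $C_P\le25$ \citep[Theorem~1.1]{BK}. Testing on quadratic forms gives $|\E\ip uX X\otimes X|\le10|u|$ for isotropic log-concave $X$. A sharper third-moment bound was proved earlier by \citet{Letwin}.

\item[(P2)] For log-concave laws and $q\ge p\ge1$, Borell's lemma gives $\sigma_q\le C(q/p)\sigma_p$.

\item[(P3)] Let $\nu$ be log-concave, and let $(X^0,X^1)$ be a $W_2$-optimal coupling of $\pi^0$ and $\pi^1$. The entropy of the law of $(1-t)X^0+tX^1$ relative to $\nu$ is convex in $t$. If $\pi^0,\nu$ have smooth positive densities and $h=\nabla\log(d\pi^0/d\nu)$ is bounded, then
\[
 H(\pi^0|\nu)\le H(\pi^1|\nu)+\E\ip{h(X^0)}{X^0-X^1}.
\]
See \citet{OttoVillani} and \citet{Cordero}.

\item[(P4)] If $F$ is subgaussian, then $\E\ip FZ\le\|Z\|\sqrt{2I(F;Z)}$. This is the Gibbs inequality, applied conditionally on $Z$.

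\item[(P5)] Let $G,G'$ be jointly Gaussian standard vectors with $\E\,G\otimes G'=rI$ and $0<r<1$. If $Z$ is generated from $G$, then $I(G';Z)\le r^2I(G;Z)$, by entropy decay along the Ornstein--Uhlenbeck semigroup. For $\psi\ge0$ and $a=1-r^2$, the reverse hypercontractivity of \citet{Borell} gives
\[
 \E\log\E[\psi(G)|G']\ge a^{-1}\log\E\,\psi(G)^a.
\]

\item[(P6)] Let $\Xi=B\xi+\Xi'\sim N(0,aI)$, where $B$ is a matrix, $\xi$ is standard Gaussian and $\Xi'$ is an independent Gaussian. For a Lipschitz map $\psi$,
\[
 \E[\psi(\Xi)|\xi]=\E\psi(\Xi)+(\E\nabla\psi(\Xi))B\xi+e,\qquad
 \|e\|^2\le a^{-1}\|B\|_\op^2\,\|\nabla\psi(\Xi)B\|^2.
\]
Indeed, $\|e\|\le\|\nabla_\xi e\|$, and $\nabla_\xi e$ is the conditional expectation given $\xi$ of the centered version of $\nabla\psi(\Xi)B$. The maximal correlation of $\xi$ and $\Xi$ is $\|B\|_\op/\sqrt a$.

\item[(P7)] A log-concave law with a density is the image, under a $1$-Lipschitz map, of its convolution with a standard Gaussian \citep[Theorem~1.2]{KP}.
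\end{enumerate}

\subsection{Heat Flow and Entropy Projections}

For a law $\nu$, let $\nu_s=\nu*N(0,sI)$. Suppose that $\nu$ is log-concave with a density, and write $e^{-V}$ for the density of $\nu_s$. The posterior $\nu^y(dx)\propto e^{-|y-x|^2/2s}\nu(dx)$ has mean $b(y)$ and covariance $A(y)$ satisfying
\begin{equation}\label{eq:posterior}
 b(y)=y-s\nabla V(y),\qquad A=s\nabla b,\qquad 0\preceq A\preceq sI,\qquad \nabla^2V=I/s-A/s^2.
\end{equation}
Now let $\nu$ and a second law $\pi$ be compactly supported. The \emph{score} $h=\nabla\log(d\pi_s/d\nu_s)$ is the difference of the two posterior means, divided by $s$. It is therefore bounded, as are its derivatives. With expectations taken under $\pi_s$, put
\[
 \sH(s)=H(\pi_s|\nu_s),\qquad \sJ(s)=\|h\|^2,\qquad \sV(s)=\|h-\E h\|^2.
\]

\begin{lemma}\label{lem:heat}
The function $\sH$ is convex, $\sH\le H(\pi|\nu)$, $\sH'=-\sJ/2$, and
\begin{equation}\label{eq:variance-flow}
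 \sV'=-\|\nabla h\|^2-2\sV/s+2\Cov(Ah,h)/s^2.
\end{equation}
If $\pi$ and $\nu$ have the same barycenter, then $\sH(s)=O(s^{-2})$ as $s\to\infty$, and
\begin{equation}\label{eq:centered}
 W_2(\pi_s,\nu_s)\le\frac12\int_s^\infty\sqrt{\sV(r)}\,dr,\qquad
 \sH(s)\le\sqrt{\sV(s)}\,W_2(\pi_s,\nu_s).
\end{equation}
\end{lemma}

In particular, convexity gives $s\sJ(s)\le2H(\pi|\nu)$ and $s\sJ(s)\le4\sH(s/2)$. The next lemma is a case of the projection theorem of \citet{Csiszar}.

\begin{lemma}\label{lem:projection}
Let $\nu$ be log-concave with a density. Let $\psi_1,\dots,\psi_l$ be convex functions, bounded below and of polynomial growth. Let $\mathcal P$ be the set of laws with $\int\psi_j\,d\pi\le0$ for all $j$. If $\nu$ is compactly supported, we may also prescribe the barycenter in the definition of $\mathcal P$. Suppose that some $\pi^0\in\mathcal P$ has $H(\pi^0|\nu)<\infty$ and $\int\psi_j\,d\pi^0<0$ for all $j$. Then there is a log-concave $\tilde\nu\in\mathcal P$ such that
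\[
 H(\pi|\tilde\nu)+H(\tilde\nu|\nu)\le H(\pi|\nu)\qquad\text{for all }\pi\in\mathcal P.
\]
\end{lemma}

\section{Gaussian Vectors and Barycenters of Small Entropy}\label{sec:width}

A log-concave law with small covariance may still have distant barycenters of low cost. This section shows that there are too few of them to correlate with a Gaussian vector.

\begin{lemma}\label{lem:width}
For every $\varepsilon\in(0,1)$ there is $\theta>0$ with the following property. Let $\nu$ be centered and log-concave, with a density and $\Cov\nu\preceq\theta I$. If $\|T\|_\op\le1$ and $\xi$ is standard Gaussian, then
\[
 \E\sup_y\bigl[\ip{T\xi}y-\varepsilon|y|^2-\varepsilon\Lambda^*_\nu(y)\bigr]\le2\varepsilon\rank T.
\]
\end{lemma}

\begin{proof}
The map $T^\top$ does not increase lengths, the covariance bound or entropy costs. We may therefore push $\nu$ forward and assume that $T$ is the identity of $\R^r$, with $r\ge1$.

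First consider a centered log-concave density $e^{-V}$ on $\R^j$ with covariance at most $I$. Jensen's inequality and the Gaussian bound on entropy give $V(0)\le\int Ve^{-V}\le2j$. Since $V(x/2)\le V(x)/2+j$, we have $\int e^{-V/2}\le e^{2j}$. If $\pi$ has barycenter $y$, then
\[
 V(y)\le\int V\,d\pi\le2H(\pi|e^{-V})+4j.
\]
By convexity, the set $\{\Lambda^*\le q\}$ dilated by $j/(q+j)$ lies in $\{V\le6j\}$. The latter has volume at most $e^{6j}$, so $\{\Lambda^*\le q\}$ has volume at most $e^{6j}(1+q/j)^j$.

For an integer $q\ge r$, let $K_q$ be the closure of $\{\Lambda_\nu^*\le q\}$. Applying the preceding bound to marginals, we see that every $j$-dimensional projection of $K_q$ has volume at most $(C\sqrt\theta\,q/j)^j$. Kubota's formula then bounds the intrinsic volumes:
\[
 V_j(K_q)\le(Cr/j)^{j/2}(C\sqrt\theta\,q/j)^j\le(C\theta^{1/3}q/j)^{3j/2},\qquad1\le j\le r.
\]
Hence $\sum_{j\ge0}V_j(K_q)\le e^{\beta q}$ with $\beta=C\theta^{1/3}$. The Gaussian formula for the Wills functional \citep{Vitale} states that
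\[
 \E\exp\sup_{y\in K_q}\bigl(\ip\xi y-|y|^2/2\bigr)=\sum_{j=0}^r(2\pi)^{-j/2}V_j(K_q).
\]
Let $S_q=\sup_{y\in K_q}(\ip\xi y-\varepsilon|y|^2/2)\ge0$. Since $\varepsilon K_q\subset K_q$, we obtain $\E e^{\varepsilon S_q}\le e^{\beta q}$.

Each $y$ of finite cost lies in some $K_q$ with $q\le\Lambda_\nu^*(y)+r$. Also $(x-u)_+\le e^{-u}(e^x-1)$ for $x,u\ge0$. The expectation in the statement is thus at most
\[
 \varepsilon r+\sum_{q\ge r}\E(S_q-\varepsilon q)_+
 \le\varepsilon r+\varepsilon^{-1}\sum_{q\ge1}e^{-\varepsilon^2q}(e^{\beta q}-1).
\]
The last term is at most $\varepsilon$ when $\theta$ is small.
\end{proof}

\section{Quantization Across Scales}\label{sec:quant}

Fix a bounded centered random vector $F$. For $t>0$, define
\begin{equation}\label{eq:quantizer}
 v(t)=\max_z\Bigl\{2\E\ip Fz-\|z\|^2-\|\bar z\|^2-t^{-1}I(F;z)\Bigr\},\qquad\bar z=\E[z|F],
\end{equation}
where $z$ is generated from $F$ and $|z|\le\|F\|_\infty$. The admissible joint laws form a compact set on which the objective is upper semicontinuous. Choose a maximizer $z_t$, and put $I_t=I(F;z_t)$.

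Without the term $\|\bar z\|^2$, this is the usual rate--distortion problem. That term produces the negative square in \eqref{eq:local}, which will absorb our approximation errors.

Let $\mathcal A$ be a $\sigma$-field of data that contains $F$ and is independent of the randomness used to generate $z_t$. Given $\cB\subset\mathcal A$, draw $z_t'$ from the conditional law of $z_t$ given $\cB$, using fresh randomness. Put
\[
 u=\E[z_t-z_t'|\mathcal A]=\bar z_t-\E[\bar z_t|\cB].
\]
The vector $u$ is orthogonal to every $\cB$-measurable vector.

\begin{lemma}\label{lem:quantizer}
For every $t>0$, we have $\|z_t\|\le2\|F\|$, $I_t\le t\|F\|^2/2$, and
\begin{align}
 \|F-2z_t\|^2&\le4\int_t^\infty I_r\,\frac{dr}{r^2},\label{eq:fine}\\
 \|\E[F|Z]\|^2&\le2\int_0^tI_r\,\frac{dr}{r^2}+\frac2tI(F;Z)\quad\text{for every random variable }Z.\label{eq:coarse}
\end{align}
For every $\cB\subset\mathcal A$,
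\begin{gather}
 I(F;z_t|\cB)\le2t\bigl(\E\ip Fu-\|u\|^2\bigr),\label{eq:local}\\
 \|z_t-z_t'\|^2\le4I_t/t+2\|u\|^2,\qquad I(\mathcal A;z_t,z_t')\le2I_t.\label{eq:pair}
\end{gather}
\end{lemma}

\begin{proof}
The quadratic part of \eqref{eq:quantizer} equals
\begin{equation}\label{eq:quadratic}
 \tfrac12\|F\|^2-2\|\bar z-F/2\|^2-\|z-\bar z\|^2\le\tfrac12\|F\|^2-\tfrac14\|F-2z\|^2.
\end{equation}
The first two bounds follow from $v(t)\ge0$. Finitely valued approximations of $F/2$ show that $v(\infty)=\|F\|^2/2$. The quadratic part is also at most $\|\E[F|z]\|^2\le2\|F\|_\infty^2I(F;z)$, by Pinsker's inequality, so $v(0+)=0$. As a function of $1/t$, the value $v$ is convex with subgradient $-I_t$. Hence $v(t)=\int_0^tI_r\,dr/r^2$. Now \eqref{eq:quadratic} gives \eqref{eq:fine}, and the competitor $z=\E[F|Z]/2$ gives \eqref{eq:coarse}.

For \eqref{eq:local}, replace $z_t$ by $z_t'$ with probability $\lambda$. The joint law with $\cB$ is unchanged, so $I(F;z_t)$ decreases by at least $\lambda I(F;z_t|\cB)$. The term $\|z_t\|^2$ is unchanged, and $\E\ip F{z_t}$ decreases by $\lambda\E\ip Fu$. The new value of $\|\bar z\|^2$ is at most
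\[
 \|\bar z_t-\lambda u\|^2=\|\bar z_t\|^2-2\lambda\|u\|^2+O(\lambda^2).
\]
Maximality gives \eqref{eq:local} as $\lambda\downarrow0$.

Averaging two conditionally independent copies of $z_t$ preserves $\bar z_t$, lowers $\|z_t\|^2$ by $\|z_t-\bar z_t\|^2/2$, and at most doubles the information. Therefore $\|z_t-\bar z_t\|^2\le2I_t/t$. The first bound in \eqref{eq:pair} follows from $\|z_t-z_t'\|^2=2\|z_t-\bar z_t\|^2+2\|u\|^2$. For the second, $z_t$ and $z_t'$ are conditionally independent given $\mathcal A$, and each has mutual information at most $I_t$ with $\mathcal A$.
\end{proof}

The integrals in Lemma~\ref{lem:quantizer} may involve an unbounded number of scales. The next lemma shows that a small error in $F$ stays small after summation over all of them.

\begin{lemma}\label{lem:error}
Let a square-integrable vector $e$ and a $\sigma$-field $\cF$ be part of the data, and let $g\ge16$. There is a function $d\ge0$ with
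\[
 \int_0^\infty d(t)\,\frac{dt}t\le2\|e\|^2\log(2g)
\]
and the following property. For each $t$, one can add to the data a variable $Z$, generated from $(e,\cF)$, such that $I(e;Z|\cF)\le2td(t)$ and, whenever $\cB\supset\sigma(\cF,Z)$,
\[
 \E\ip eu\le2d(t)+\tfrac12\|u\|^2+\frac{3I_t}{t\sqrt g}.
\]
\end{lemma}

\begin{proof}
Let
\[
 r(t)=\inf_Z\bigl\{\|e-\E[e|\cF,Z]\|^2+t^{-1}I(e;Z|\cF)\bigr\},\qquad d(t)=r(t)-r(2gt).
\]
Since $r$ is nonincreasing with values in $[0,\|e\|^2]$, we have $\int d(t)\,dt/t\le\|e\|^2\log(2g)$. We argue as if the infima below are attained. Using near-minimizers adds an arbitrarily small amount to $d(t)$, which the factor $2$ in the statement allows.

Let $Z$ be optimal at $t$, with squared error $D$ and information $i$. Testing $Z$ at $2t$ gives $i\le2t(r(t)-r(2t))\le2td(t)$. Next choose $Z'$ to minimize $D'+i'/(gt)$, where
\[
 e''=e-\E[e|\cF,Z,Z'],\qquad D'=\|e''\|^2,\qquad i'=I(e;Z'|\cF,Z).
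\]
Then $i'\le gt(D-D')$. Testing $(Z,Z')$ at $2gt$ gives $r(2gt)\le r(t)-(D-D')/2$. Thus
\[
 e=\E[e|\cF,Z]+e'+e'',\qquad\|e'\|^2=D-D'\le2d(t).
\]
The first summand is orthogonal to $u$, and $\E\ip{e'}u\le2d(t)+\|u\|^2/4$.

Appending $(z_t,z_t')$ to $Z'$ costs at most $2I_t$ in information and cannot improve on the minimum. So the conditional expectation of $e''$ given $(\cF,Z,Z',z_t,z_t')$ has squared norm at most $2I_t/(gt)$. By \eqref{eq:pair},
\[
 \E\ip{e''}u=\E\ip{e''}{z_t-z_t'}\le\sqrt{2I_t/(gt)}\,\|z_t-z_t'\|\le g^{-1/2}\bigl(3I_t/t+\|u\|^2\bigr).\qedhere
\]
\end{proof}

\section{Stable Laws and Posterior Covariance}\label{sec:stable}

In this section we bound the last term of \eqref{eq:variance-flow}. Throughout, $U$ and $U'$ are independent bounded random vectors, $C_P(U')\le25$, and $\pi$ is the law of $U+U'$. The vector $U$ need not be log-concave.

\begin{definition}
Let $K\ge1$, $s_0\ge25$, and $Y=U+U'+\sqrt{s_0}\,G$, with $G$ an independent standard Gaussian. The pair $(U,U')$ is \emph{$(K,s_0)$-stable} if
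\[
 I(U;Z)\le K\,I(U;Z|Y)
\]
whenever $Z$ is generated from $U$ and $I(U;Z)<\infty$.
\end{definition}

\subsection{Two Consequences of Stability}

\begin{lemma}\label{lem:stable}
Let $(U,U')$ be $(K,s_0)$-stable, and put $L=4Ks_0$.
\begin{enumerate}
\item[(i)] We have $\Cov\pi\preceq LI$, and $C_P(\pi_s)\le L+s$ for $s\ge s_0$.
\item[(ii)] Let $\Gamma\sim N(0,\sigma^2I)$ be independent of $(U,U')$, with $\sigma^2\ge2s_0$, and put $Y'=U+U'+\Gamma$. If $Z$ is generated from $(U,\Gamma)$ and $I(U,\Gamma;Z)<\infty$, then
\[
 I(U,\Gamma;Z)\le(1+2Ks_0/\sigma^2)\,I(\Gamma;Z|U)+K\,I(U,\Gamma;Z|Y').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For bounded $f$, let $Z=\pm1$ with conditional probabilities $(1\pm\lambda f(U))/2$. As $\lambda\to0$, stability gives $\Var f(U)\le K\,\E\Var(f(U)|Y)$. Take $f(U)=\E[\phi(Y)|U]$ with $\phi$ Lipschitz. Using $\phi(Y)$ as a predictor of $f(U)$, we get
\[
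 \Var\phi(Y)\le(1+K)\,\E\Var(\phi(Y)|U)\le(1+K)(25+s_0)\|\nabla\phi(Y)\|^2.
\]
So $C_P(\pi_{s_0})\le L$, and both claims follow.

(ii) Let $\ell(z|y)$ be the density of the law of $Z$ given $Y'=y$, relative to the law of $Z$. Let $\tilde\ell(z|\cdot)$ be its convolution with $N(0,(\sigma^2-s_0)I)$. The Gibbs inequality gives $I(Y;Z)\ge\E\log\tilde\ell(Z|Y)$. Condition on $(U,U',Z)$ and apply (P5) to $\ell(Z|U+U'+\cdot)$, with $a=1-s_0/\sigma^2$. Then apply the Gibbs inequality to the conditional law of $\Gamma$. This yields
\[
 I(Y;Z)\ge\E\log\ell(Z|Y')-a^{-1}I(\Gamma;Z|U)=I(Y';Z)-a^{-1}I(\Gamma;Z|U).
\]
Now $I(Y;Z)=I(U;Z)-I(U;Z|Y)$ and $I(Y';Z)=I(U;Z)+I(\Gamma;Z|U)-I(U,\Gamma;Z|Y')$. Hence
\[
 I(U;Z|Y)\le(a^{-1}-1)I(\Gamma;Z|U)+I(U,\Gamma;Z|Y').
\]
Since $a^{-1}-1\le2s_0/\sigma^2$, stability completes the proof.
\end{proof}

\subsection{The Covariance Estimate}

\begin{proposition}\label{prop:covariance}
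For every $\varepsilon>0$ and $\kappa\ge1$ there is $\theta=\theta(\varepsilon,\kappa)\in(0,1)$ with the following property. Let $(U,U')$ be $(K,s_0)$-stable, and let $\nu$ be a compactly supported log-concave law with a density. Suppose that
\[
 s\ge4s_0,\qquad1+4Ks_0/s\le\kappa,\qquad K^2\le\theta s,\qquad\Cov\nu\preceq\theta sI.
\]
Then, in the notation of Lemma~\ref{lem:heat},
\[
 \Cov(Ah,h)\le\varepsilon\bigl(s\sJ(s)+s^2\|\nabla h\|^2+\sH(s)\bigr).
\]
\end{proposition}

\begin{proof}
Rescale so that $s=1$. Then $0\preceq A\preceq I$ and $C_P(U')\le25\theta/K^2$. Write $\sH=\sH(1)$ and $\cE=\|h\|^2+\|\nabla h\|^2+\sH$. Let $Y=U+U'+B_1\sim\pi_1$, where $B$ is an independent Brownian motion.

We use small parameters $\alpha,t_0,\tau\in(0,1/4)$, a large parameter $g_3$, and small parameters $\beta,\varepsilon_1,\theta$. They are chosen in this order, each depending only on $\varepsilon$, $\kappa$ and its predecessors.

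Put $w=Ah$. The derivative of $A$ is the third central moment of the posterior. By (P1), its contraction with $h$ has the form $A^{1/2}M_0A^{1/2}$ with $|M_0|\le10|h|$. Thus
\begin{equation}\label{eq:range}
 \nabla w=A^{1/2}M,\qquad\|M\|^2\le C\cE.
\end{equation}
We will show that $w$ is nearly determined by a variable carrying little information, while such a variable cannot predict $h-\E h$.\vspace{0.1in}

\textit{Step 1: removing $U'$.}
Let $\phi$ be $h$ or $w$, let $\Gamma=B_{1-\alpha}$, and put
\[
 F=F_\phi=\E[\phi(Y)|U,\Gamma]-\E\phi(Y).
\]
The Poincar\'e inequality for $U'+B_1-\Gamma$ gives
\begin{equation}\label{eq:smoothing}
 \|\phi(Y)-\E\phi(Y)-F\|^2\le C(\alpha+\theta)\cE.
\end{equation}
Let $z_t$ and $I_t$ be associated with $F$ as in Section~\ref{sec:quant}, and let $Y'=U+U'+\Gamma$. By the Poincar\'e inequality for $U'$, the vector $F$ differs from $\E[\phi(Y)|Y']-\E\phi(Y)$ by an error $e_1$ with $\|e_1\|^2\le C\theta\cE/K^2$.

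Apply Lemma~\ref{lem:error} to $e_1$ and $\sigma(Y')$, with $g_1=144K^2$. Call the resulting function $d_1$ and the resulting variable $Z$. By \eqref{eq:local},
\[
 I(F;z_t|Y')\le I(F;Z|Y')+I(F;z_t|Y',Z)\le6td_1(t)+I_t/(2K).
\]
Lemma~\ref{lem:stable}(ii) now gives
\begin{equation}\label{eq:backward}
 I_t\le2\kappa\,I(F;z_t|U)+12Ktd_1(t),\qquad K\int_0^\infty d_1(t)\,\frac{dt}t\le C\theta\cE.
\end{equation}

\textit{Step 2: the score has no coarse part.}
Take $\phi=h$. We have $h(Y)=\nabla V(Y)-\E[B_1|Y]$, and $\nabla V$ is $1$-Lipschitz. The vector
\[
 \E[\nabla V(Y)|U,\Gamma]-\E[\nabla V(Y)|U]
\]
is subgaussian, by Gaussian concentration in $\Gamma$. The conditional expectations of $\E[B_1|Y]$ given $(U,\Gamma)$ and given $U$ are subgaussian, by Jensen's inequality. So $F-\E[F|U]$ is a sum of three subgaussian functions of $(U,\Gamma)$. By \eqref{eq:local} and (P4),
\[
 I(F;z_t|U)\le2t\,\E\ip{F-\E[F|U]}{z_t}\le Ct\sqrt{\cE I_t}.
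\]
With \eqref{eq:backward}, this gives $I_t\le C\kappa^2t^2\cE+24Ktd_1(t)$. By \eqref{eq:coarse},
\begin{equation}\label{eq:no-coarse}
 \|\E[F_h|Z]\|^2\le C(\kappa^2t_0+\theta)\cE\qquad\text{whenever }I(F_h;Z)\le t_0^2\cE.
\end{equation}

\textit{Step 3: linearizing $w$.}
From now on $\phi=w$. Put
\[
 \cF=\sigma(U,B_{1-\alpha-\tau}),\qquad\xi=(\Gamma-B_{1-\alpha-\tau})/\sqrt\tau,\qquad\bar A=\E[A(Y)|\cF].
\]
By (P5), applied conditionally on $U$,
\begin{equation}\label{eq:last-step}
 I(F;z_t|U)\le\tau^{-1}I(F;z_t|\cF).
\end{equation}
By \eqref{eq:range} and Cauchy--Schwarz in each column, $\E[\nabla w(Y)|\cF]=\bar A^{1/2}\bar M$ with $\|\bar M\|\le\|M\|$. Let $\Pi$ be the spectral projection of $\bar A$ on $[\tau,1]$, and let $R=\sqrt\tau\,\bar A^{-1/2}\Pi\bar M$. Then (P6), together with $\|\bar A^{1/2}(I-\Pi)\|_\op^2\le\tau$, gives
\begin{equation}\label{eq:linear}
 F=\E[F|\cF]+\bar AR\xi+e_2,\qquad\|R\|^2\le C\cE,\qquad\|e_2\|^2\le C\tau^2\cE/\alpha.
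\end{equation}

Fix $t$, and let $\lambda_j$ be the squared singular values of $R$. Split $R=R_++R_0+R_-$ according to whether $t\lambda_j$ is above, inside or below the interval $[1/g_3,g_3]$. Define
\[
 a(t)=\E\sum_{t\lambda_j>g_3}\log(1+t\lambda_j),\qquad r(t)=\E\rank R_0.
\]
Integrating term by term, we find
\begin{equation}\label{eq:bands}
 \int_0^\infty a(t)\,\frac{dt}{t^2}\le C\,\frac{\log g_3}{g_3}\,\cE,\qquad
 \int_0^\infty r(t)\,\frac{dt}{t^2}\le Cg_3\cE.
\end{equation}

Apply Lemma~\ref{lem:error} to $e_2$ and $\cF$, with $g_2=(48\kappa/\tau)^2$, to obtain $d_2$ and $Z$. Let $Z_+=\sqrt t\,R_+\xi+G'$, with a fresh standard Gaussian $G'$. Define $z_t'$ and $u$ using $\cB=\sigma(\cF,Z,Z_+)$. Then
\begin{equation}\label{eq:codes}
 I(F;Z,Z_+|\cF)\le2td_2(t)+a(t).
\end{equation}
Given $\cB$, the vector $R_+\xi$ is known with mean squared error at most $\E\rank R_+/t\le a(t)/t$. Also, $\sqrt{g_3t}\,\bar AR_-\xi$ is subgaussian. By Cauchy--Schwarz, (P4) and \eqref{eq:pair},
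\begin{equation}\label{eq:outer}
 \E\ip{\bar AR_+\xi}u\le\frac{2a(t)}t+\frac{\|u\|^2}8,\qquad
 \E\ip{\bar AR_-\xi}u\le2\sqrt{\frac{I_t}{g_3t}}\;\|z_t-z_t'\|.
\end{equation}

\textit{Step 4: the middle band.}
Here we use the small covariance of $\nu$. Put
\[
 T=\sqrt{t/g_3}\,R_0,\qquad\zeta=(z_t,z_t'),\qquad m=\E[\bar AT\xi|\zeta].
\]
Then $\|T\|_\op\le1$ and $\|m\|^2\le r(t)$. For $\beta^2\le\alpha$, define
\[
 Y^*=U+U''+B_{1-\alpha-\tau}+\beta T\xi+\bigl((\alpha+\tau)I-\beta^2TT^\top\bigr)^{1/2}G'',
\]
where $U''$ is a fresh copy of $U'$ and $G''$ is a fresh standard Gaussian. Given $\cF$, the vector $Y^*$ has the same law as $Y$. Given $(\cF,\xi)$, it is independent of $\zeta$. Since $\nabla b=A$, (P6) gives
\[
 \E[b(Y^*)|\cF,\xi]=\E[b(Y)|\cF]+\beta\bar AT\xi+e_3,\qquad\|e_3\|^2\le\beta^4r(t)/\alpha.
\]
The conditional law of $Y^*$ given $\zeta$ has expected entropy $\sH+I(Y^*;\zeta)\le\sH+2I_t$ relative to $\nu_1$. The kernel $y\mapsto\nu^y$ maps $\nu_1$ to $\nu$. Hence $y_1=\E[b(Y^*)|\zeta]$ satisfies $\E\Lambda_\nu^*(y_1)\le\sH+2I_t$. The same bound holds for the vector $y_0$ obtained with $\beta=0$.

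Let $\check\nu$ be the law of the difference of two independent samples from $\nu$. It is centered and log-concave, with covariance at most $2\theta I$. The $\zeta$-measurable vector $y=y_1-y_0$ satisfies
\[
 y=\beta m+\E[e_3|\zeta],\qquad\|y\|^2\le4r(t),\qquad\E\Lambda^*_{\check\nu}(y)\le2\sH+4I_t.
\]
Apply Lemma~\ref{lem:width} conditionally on $\cF$, with the matrix $\bar AT$ and parameter $\varepsilon_1$. For small $\theta$, it gives
\[
 \E\ip my=\E\ip{\bar AT\xi}y\le6\varepsilon_1\bigl(r(t)+I_t+\sH\bigr).
\]
On the other hand, $\E\ip my\ge\beta\|m\|^2-\beta^2r(t)/\sqrt\alpha$. Choosing $\beta$ and then $\varepsilon_1$ small, we get $\|m\|^2\le g_3^{-5}(r(t)+I_t+\sH)$. Therefore
\begin{equation}\label{eq:middle}
 \E\ip{\bar AR_0\xi}u=\sqrt{g_3/t}\;\E\ip m{z_t-z_t'}
 \le g_3^{-2}\sqrt{\frac{r(t)+I_t+\sH}t}\;\|z_t-z_t'\|.
\end{equation}

\textit{Step 5: summing over scales.}
By \eqref{eq:outer}, \eqref{eq:middle}, \eqref{eq:pair} and Young's inequality, for $g_3\ge256$,
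\[
 \E\ip{\bar A(R_0+R_-)\xi}u\le\frac{\|u\|^2}8+\frac Ct\Bigl(\frac{I_t}{\sqrt{g_3}}+\frac{r(t)+\sH}{g_3^3}\Bigr).
\]
Insert \eqref{eq:linear} into \eqref{eq:local}. The multiples of $\|u\|^2$ in our bounds add up to $3/4$, so the negative square absorbs them. Adding \eqref{eq:codes}, we obtain
\[
 I(F;z_t|\cF)\le6td_2(t)+5a(t)+\Bigl(\frac6{\sqrt{g_2}}+\frac C{\sqrt{g_3}}\Bigr)I_t+\frac{C(r(t)+\sH)}{g_3^3}.
\]
Substitute this into \eqref{eq:last-step} and \eqref{eq:backward}. For large $g_3$, the coefficient of $I_t$ on the right is at most $1/2$. Integrating, and using \eqref{eq:linear} and \eqref{eq:bands}, we find
\[
 \int_{t_0^2}^\infty I_t\,\frac{dt}{t^2}
 \le C\Bigl(\frac{\kappa\tau\log(2g_2)}\alpha+\frac{\kappa\log g_3}{\tau g_3}+\frac\kappa{\tau g_3^2t_0^2}+\theta\Bigr)\cE\le\alpha\cE.
\]
For the last inequality, we choose $\tau$ small, then $g_3$ large, and finally $\theta$ small.

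Let $z=z_{t_0^2}$. By Lemma~\ref{lem:quantizer}, $\|F_w-2z\|^2\le4\alpha\cE$, $\|z\|^2\le4\cE$, and $I(F_h;z)\le I(F_w;z)\le t_0^2\cE$. So \eqref{eq:no-coarse} applies to $z$. With \eqref{eq:smoothing},
\begin{align*}
 \Cov(w,h)&\le C(\alpha+\theta)\cE+\|F_w-2z\|\,\|F_h\|+2\|z\|\,\|\E[F_h|z]\|\\
 &\le C\bigl(\sqrt\alpha+\kappa\sqrt{t_0}+\sqrt\theta\bigr)\cE.
\end{align*}
This is at most $\varepsilon\cE$ when $\alpha$, $t_0$ and $\theta$ are small.
\end{proof}

\section{Contraction of Relative Entropy}\label{sec:contraction}

We apply Proposition~\ref{prop:covariance} twice to an extremal counterexample. The first application shows that its score is nearly constant. The second shows that it is not far from a law with the same barycenter and much smaller entropy.

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
The constant $K\ge8$ is fixed at the end, and the constants $C$ below do not depend on it. Put
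\[
 s_0=\max\{144,\;K^2/\theta(K^{-2},K+1)\},\qquad s_1=Ks_0/2,\qquad L=4Ks_0.
\]

\textit{Step 1: an extremal law is stable.}
Suppose that
\[
 \rho\longmapsto H(\mathcal T\rho|\mathcal T\mu)-(1-1/K)H(\rho|\mu)
\]
takes a positive value. On laws carried by the compact support of $\mu$, the first term is weakly continuous, by dominated convergence for the smoothed densities. Relative entropy is lower semicontinuous. Hence there is a maximizer $\rho$. Put $H=H(\rho|\mu)\in(0,\infty)$.

Let $X\sim\rho$, $U=(\delta_iX)_i$ and $U'=(X_i)_i$. By (P1), $C_P(U')\le25$. Let $Z$ be generated from $U$, with finite information, and evaluate the functional at the conditional law of $X$ given $Z$. Its average exceeds the value at $\rho$ by $I(Y;Z)-(1-1/K)I(U;Z)$. By maximality this is nonpositive, so $(U,U')$ is $(K,s_0)$-stable.

Let $\pi$ be the law of $U+U'$, and let $\nu$ be the corresponding law when $X\sim\mu$. Then $\nu$ is log-concave with a density, $\Cov\nu\preceq2I$, and $H(\pi|\nu)\le H$.\vspace{0.1in}

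\textit{Step 2: the score is nearly constant.}
Let $\sH,\sJ,\sV$ refer to the pair $(\pi,\nu)$. We have $\sH\le H$ and $\sH(s_0)\ge(1-1/K)H$. By convexity,
\begin{equation}\label{eq:survival}
 \sJ(s)\le\frac{2H}{Ks_0}\quad(s\ge s_0),\qquad\sH(s_1)\ge H/2.
\end{equation}
For $s\ge4s_0$, Proposition~\ref{prop:covariance} applies with $\varepsilon=K^{-2}$ and $\kappa=K+1$. By \eqref{eq:variance-flow},
\[
 (s^2\sV)'\le2K^{-2}(s\sJ+\sH)\le6H/K^2.
\]
Integrating from $4s_0$ to $s_1$, and using $\sV(4s_0)\le\sJ(4s_0)$, we get
\begin{equation}\label{eq:constant-score}
 \sV(s_1)\le\frac{70H}{K^2s_1}.
\end{equation}

\textit{Step 3: matching the barycenter.}
Let $m$ be the barycenter of $\pi$. Couple $X^0\sim\mu$ and $X^1\sim\rho$ optimally, and let $X_i'$ be independent with the laws of $(1-\delta_i)X^0+\delta_iX^1$. Let $\pi'$ be the law of $(\delta_i\bar X+X_i')_i$, where $\bar X\sim\mu$ is independent. Its barycenter is $m$, and (P3) gives
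\[
 H(\pi'|\nu)\le\sum_i\delta_iH\le H/4.
\]
By Lemma~\ref{lem:stable}(i), $\Cov\pi\preceq LI$. Thus $\delta_i^2\Cov\rho\preceq LI$, and $\Cov\pi'\preceq(3+2L)I\preceq4LI$.

Apply Lemma~\ref{lem:projection} with barycenter $m$ and the functions $\ip e{x-m}^2-4L$, where $e$ runs over a $\frac12$-net of the unit sphere. Both $\pi$ and $\pi'$ are admissible. We obtain a compactly supported log-concave law $\tilde\nu$ with barycenter $m$ and
\[
 \Cov\tilde\nu\preceq16LI,\qquad H(\tilde\nu|\nu)\le H/4,\qquad H(\pi|\tilde\nu)\le H.
\]

\textit{Step 4: the distance to $\tilde\nu$.}
Let $\tilde h,\tilde\sH,\tilde\sV$ refer to the pair $(\pi,\tilde\nu)$. Let $\varepsilon_0\le1/4$ be a universal constant, chosen below, and put $s_2=16L/\theta(\varepsilon_0,2)$. For $s\ge s_2$, Proposition~\ref{prop:covariance} applies with $\varepsilon=\varepsilon_0$ and $\kappa=2$. Also $\|\nabla\tilde h\|^2\ge\tilde\sV/(2s)$, by Lemma~\ref{lem:stable}(i). So \eqref{eq:variance-flow} gives
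\[
 \tilde\sV'(s)\le-\frac9{4s}\tilde\sV(s)+\frac{10\varepsilon_0}{s^2}\tilde\sH(s/2),\qquad s\ge s_2.
\]
The number $M=\sup_{s\ge s_2}(s/s_2)^{9/8}\tilde\sH(s)$ is finite by Lemma~\ref{lem:heat}. For $s\ge s_2$, we have $\tilde\sH(s/2)\le3(M+H)(s_2/s)^{9/8}$. For all $s$, we have $\tilde\sV(s)\le2H/s$. Integrating the differential inequality, we find
\[
 \tilde\sV(s)\le C(H+\varepsilon_0M)\,s_2^{9/8}s^{-17/8},\qquad s\ge s_2,
\]
with $C$ independent of $\varepsilon_0$. The two inequalities in \eqref{eq:centered} then give $M\le C(H+\varepsilon_0M)$. Fix $\varepsilon_0$ small enough that this implies $M\le CH$. The ratio $s_2/s_1$ is now a universal constant, so
\begin{equation}\label{eq:distance}
 W_2(\pi_{s_1},\tilde\nu_{s_1})\le\frac12\int_{s_1}^\infty\sqrt{\tilde\sV(s)}\,ds\le C\sqrt{s_1H}.
\end{equation}

\textit{Step 5: conclusion.}
Apply (P3) to $\pi_{s_1}$ and $\tilde\nu_{s_1}$, with reference $\nu_{s_1}$. The two laws have the same barycenter, so the mean of the score does not contribute. By \eqref{eq:survival}, \eqref{eq:constant-score} and \eqref{eq:distance},
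\[
 \frac H2\le\sH(s_1)\le H(\tilde\nu|\nu)+\sqrt{\sV(s_1)}\,W_2(\pi_{s_1},\tilde\nu_{s_1})\le\frac H4+\frac{CH}K.
\]
For a sufficiently large universal $K$, this is a contradiction.
\end{proof}

\section{Entropy of the Posterior Measures}\label{sec:posterior}

This section proves concentration for laws that are subgaussian up to a given level. Nothing is assumed about larger deviations.

\begin{proposition}\label{prop:regular}
Let $p\ge1$, and let $\mu$ be a compactly supported log-concave law with a density such that
\begin{equation}\label{eq:regular}
 \log\int e^{\ip\theta x}d\mu(x)\le|\theta|^2/2\qquad\text{for }|\theta|\le\sqrt p.
\end{equation}
Then any two Borel sets of measure at least $e^{-p}$ are within distance $C\sqrt p$.
\end{proposition}

Condition \eqref{eq:regular} implies that $\mu$ is centered and $\Cov\mu\preceq I$. Let $\Delta$ be the diameter of the support of $\mu$. We first prove an entropy inequality for convex perturbations of $\mu$, and then estimate its weight for the posteriors of \eqref{eq:channel}.

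\begin{lemma}\label{lem:needle}
Let $\varphi$ be smooth and convex, let $\pi\propto e^{-\varphi}\mu$, and let $P\ge1$. Put
\[
 N_x(g)=\sup\{|\ip gv|:\ |v|\le\Delta,\ D_\varphi(x,v)\le P\}.
\]
Every $C^1$ function $\omega:\R^n\to[0,1]$ satisfies
\[
 \Ent_\pi\omega\le C\int N_x(\nabla\omega(x))\,d\pi(x)+\int\omega\,d\pi+e^{-P}.
\]
\end{lemma}

\begin{proof}
We may assume that $m=\int\omega\,d\pi>0$. Consider the continuous functions
\[
 f_1=(m-\omega)e^{-\varphi},\qquad
 f_2=\bigl(\omega\log(\omega/m)-CN_x(\nabla\omega)-\omega-e^{-P}\bigr)e^{-\varphi}.
\]
Among log-concave laws on the support of $\mu$ with $\int f_1\ge0$, the maximum of $\int f_2$ is attained at a point mass or at a log-affine law on a segment \citep{FG}. For an admissible point mass, $f_2\le0$. On a segment, the constraint says that the mean of $\omega$ after weighting by $e^{-\varphi}$ is at most $m$. It therefore suffices to prove the lemma when $\pi$ has density $e^{-\Phi}$ on a segment, with $\Phi-\varphi$ affine.

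Let $x$ be an interior point, and orient the segment so that $t=\pi(x,\infty)\le1/2$. Put $\lambda=e^{-\Phi(x)}/t$; convexity gives $\lambda\ge\Phi'(x)$. Let $r(x)=r$ be the largest number such that $x-r$ lies in the segment and $D_\Phi(x,-r)\le P$. We claim that
\begin{equation}\label{eq:hazard}
 r\lambda\ge\tfrac14\min\{\log(1/t),P\}.
\end{equation}
The tail function is log-concave, so $\pi(x-r,\infty)\le te^{\lambda r}$. If \eqref{eq:hazard} fails, this is at most $\sqrt t$, and thus $\pi(-\infty,x-r)\ge1/4$. In that case $x-r$ is an interior point and $D_\Phi(x,-r)=P$. Hence $\Phi(x-r)-\Phi(x)\ge P-r\lambda\ge P/2$. By convexity,
\[
 \pi(-\infty,x-r)\le2re^{-\Phi(x)}/P\le r\lambda/P<1/4,
\]
a contradiction.

For $0<u<1$, let $\beta_u=\pi(\omega>u)$. Suppose that $0<\beta_u\le1/2$. The interval of points whose two tails have mass at least $\beta_u/3$ meets both $\{\omega>u\}$ and its complement. It therefore contains a point $x$ with $\omega(x)=u$. At that point, \eqref{eq:hazard} gives
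\[
 r(x)e^{-\Phi(x)}\ge c\beta_u\min\{\log(1/\beta_u),P\}\ge c\bigl(\beta_u\log(1/\beta_u)-e^{-P}\bigr).
\]
If $\beta_u>1/2$, then $\beta_u\log(1/\beta_u)\le\beta_u$. Entropy is convex and homogeneous, so
\[
 \Ent_\pi\omega\le\int_0^1\beta_u\log(1/\beta_u)\,du\le C\int r|\omega'|\,d\pi+\int\omega\,d\pi+e^{-P},
\]
by the coarea formula. Finally, $r(x)|\omega'(x)|\le N_x(\nabla\omega(x))$.
\end{proof}

\begin{lemma}\label{lem:section}
Assume \eqref{eq:regular}, and let $1\le P\le p$ and $s\ge144$. Let $\mu_s$ have density $e^{-V}$, and put $S(y)=\{v:D_V(y,v)\le P\}$ and $R=6\sqrt{sP}$. If $\eta\sim\mu_s$, then for every $g\in\R^n$,
\[
 \E\sup\{\ip gv:\ v\in S(\eta),\ |v|\le R\}\le R|g|/2.
\]
\end{lemma}

\begin{proof}
Let $|g|=1$, $v\in S(y)$ and $|v|\le R$. Since $0\preceq\nabla^2V\preceq I/s$, we have
\[
 \tfrac s2|\nabla V(y+v)-\nabla V(y)|^2\le D_V(y,v)\le P.
\]
By \eqref{eq:posterior}, $|b(y+v)-b(y)-v|\le\sqrt{2sP}$. The posterior $\mu^{y+v}$ is the exponential tilt of $\mu^y$ by $v/s$, and all such tilts have covariance at most $sI$. Thus $H(\mu^{y+v}|\mu^y)\le|v|^2/(2s)\le18P$. The Gibbs inequality gives
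\[
 \ip gv\le\sqrt{2sP}-\ip g{b(y)}+P^{-1/2}\Bigl(18P+\log\int e^{\sqrt P\ip gx}d\mu^y(x)\Bigr).
\]
The right side does not depend on $v$. Since $\E\mu^\eta=\mu$, Jensen's inequality and \eqref{eq:regular} bound its expectation by $\sqrt{2sP}+18.5\sqrt P\le3\sqrt{sP}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Use the observation \eqref{eq:channel} with $X\sim\mu$ and $\delta_i=2^{-i-2}$, where $k$ is so large that $2^{-k}\Delta\le1$. Let $1\le P\le p$, and use the notation of Lemma~\ref{lem:section} with $s=s_0$. The law of $X$ given $Y$ is
\[
 \pi^Y\propto e^{-\varphi}\mu,\qquad\varphi(x)=\sum_{i=1}^kV(Y_i-\delta_ix).
\]
Apply Theorem~\ref{thm:contraction} to $\rho\propto\omega\mu$. By the chain rule,
\begin{equation}\label{eq:factorization}
 \Ent_\mu\omega\le K\,\E\Ent_{\pi^Y}\omega.
\end{equation}

The vectors $\eta_i=Y_i-\delta_iX$ have law $\mu_s$ and are independent of each other and of $X$. If $D_\varphi(X,v)\le P$, then $-\delta_iv\in S(\eta_i)$ for every $i$. Define
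\[
 a_i=\sup_{|g|=1}\E\sup\{\ip gv:\ |v|\le\Delta,\ \delta_jv\in S(\eta_j)\text{ for }i\le j\le k\},\qquad a_{k+1}=\Delta.
\]
Write $h_S$ for the support function of a set $S$. The support function of $S(\eta_i)\cap\{|v|\le R\}$ at $g$ equals
\[
 \inf_{g=g'+g''}\bigl(h_{S(\eta_i)}(g')+R|g''|\bigr).
\]
For any such decomposition, the supremum in the definition of $a_i$ has conditional expectation, given $\eta_i$, at most $\delta_i^{-1}h_{S(\eta_i)}(g')+a_{i+1}|g''|$. Lemma~\ref{lem:section} therefore gives
\[
 a_i\le\tfrac12\max\{R/\delta_i,\,a_{i+1}\}.
\]
Iterating, we get $a_1\le\max\{4R,2^{-k}\Delta\}\le C\sqrt P$.

By independence, $\E N_X(\nabla\omega(X))\le2a_1\int|\nabla\omega|\,d\mu$. Lemma~\ref{lem:needle} and \eqref{eq:factorization} now show that
\begin{equation}\label{eq:L1}
 \Ent_\mu\omega\le C\sqrt P\int|\nabla\omega|\,d\mu+K\Bigl(\int\omega\,d\mu+e^{-P}\Bigr),\qquad1\le P\le p.
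\end{equation}
By mollification, this holds for all Lipschitz $\omega$ with values in $[0,1]$.

Let $f$ be $1$-Lipschitz, and put $\beta(u)=\mu(f>u)$. Apply \eqref{eq:L1} to $\min\{1,(f-u)_+/\epsilon\}$ with $P=\log(1/\beta(u))$, and let $\epsilon\downarrow0$. For almost every $u$ with $4K\le P\le p$, we obtain $\beta P/2\le-C\sqrt P\,\beta'$. On this range, the nondecreasing function $\sqrt{\log(1/\beta)}$ thus has derivative at least $c$. The range consequently has length at most $C\sqrt p$.

By (P1) and Chebyshev's inequality, $\beta(\E f+5e^{2K})\le e^{-4K}$. Hence $\mu(f>\E f+C\sqrt p)<e^{-p}$. Apply this to $f$ and $-f$, where $f$ is the distance to one of the two given sets.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:completion}

A bound on $\sigma_p$ alone does not give \eqref{eq:regular} for small $\theta$. We obtain that condition by translating the two sets and changing the reference measure.

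\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with (b). By (P2), we may assume that $p\ge2$. Passing to the affine hull of the support, we may assume that $\mu$ is centered and has a density. Rescale so that $\sigma_p=c\sqrt p$, with $c$ small. Expanding the exponential and using (P2), we get
\[
 \log\int e^{\ip\theta x}d\mu(x)\le p\qquad\text{for }|\theta|\le2\sqrt p.
\]
By (P7), it is enough to show that $\dist(A,B)\le C\sqrt p$ whenever $\mu_1(A),\mu_1(B)\ge e^{-p}$.\vspace{0.1in}

\textit{Step 1: a subgaussian law on each set.}
Let $\Lambda_A$ be the logarithmic Laplace transform of $\mu_1(\cdot|A)$. It is at most $4p$ on the ball $|\theta|\le2\sqrt p$. Let $\theta_0$ maximize $\Lambda_A(\theta)-5|\theta|^2$ on this ball. The maximum is nonnegative, so $|\theta_0|^2\le4p/5$.

Let $\rho_A$ be the exponential tilt of $\mu_1(\cdot|A)$ by $\theta_0$. Its barycenter is $m_A=10\theta_0$, and
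\[
 H(\rho_A|\mu_1)\le p+\ip{\theta_0}{m_A}-\Lambda_A(\theta_0)\le5p.
\]
Let $\pi_A$ be the translate of $\rho_A$ by $-m_A$. It is carried by $A-m_A$, and maximality of $\theta_0$ gives
\[
 \log\int e^{\ip\theta x}d\pi_A(x)\le5|\theta|^2\qquad\text{for }|\theta|\le\sqrt p.
\]
Taking $\theta=\pm\sqrt q\,u$, we obtain
\begin{equation}\label{eq:moments}
 \int|\ip ux|^q\,d\pi_A(x)<(e^5\sqrt q)^q\qquad\text{for }|u|=1,\ 1\le q\le p.
\end{equation}
Write $e^{-V}$ for the density of $\mu_1$. Then $\nabla^2V\preceq I$. Under $\mu_1$, the vector $\nabla V$ is a conditional expectation of a standard Gaussian, so it is subgaussian. The Gibbs inequality gives $|\int\nabla V\,d\rho_A|\le\sqrt{10p}$. Hence
\[
 H(\pi_A|\mu_1)\le H(\rho_A|\mu_1)-\Bigl\langle m_A,\int\nabla V\,d\rho_A\Bigr\rangle+\tfrac12|m_A|^2\le Cp.
\]
Construct $m_B$ and $\pi_B$ in the same way.\vspace{0.1in}

\textit{Step 2: a common log-concave reference.}
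Apply Lemma~\ref{lem:projection} to $\mu_1$ and the functions $|\ip ux|^q-(e^5\sqrt q)^q$. Here $q$ runs over the integers in $[1,p]$, and $u$ runs over a $\frac12$-net of the unit sphere. By \eqref{eq:moments}, both $\pi_A$ and $\pi_B$ are admissible. We obtain a log-concave law $\tilde\mu$ with $\sigma_q(\tilde\mu)\le C\sqrt q$ for these $q$, and
\[
 H(\pi_A|\tilde\mu)\le Cp,\qquad H(\pi_B|\tilde\mu)\le Cp.
\]
In particular, $A-m_A$ and $B-m_B$ have $\tilde\mu$-measure at least $e^{-Cp}$.

Condition $\tilde\mu$ on a sufficiently large ball, and call the result $\hat\mu$. The moment bounds persist, and both sets have $\hat\mu$-measure at least $e^{-p'}$, where $p\le p'\le Cp$. By (P2),
\[
 \sigma_q(\hat\mu)\le C\max\{\sqrt q,\ q/\sqrt{p'}\}\qquad\text{for all }q\ge1.
\]
Expanding the exponential, we see that the centered logarithmic Laplace transform of $\hat\mu$ is at most $C|\theta|^2$ for $|\theta|\le c\sqrt{p'}$. After centering and dilation by a universal factor, $\hat\mu$ satisfies \eqref{eq:regular} at level $p'$. Proposition~\ref{prop:regular} gives
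\[
 \dist(A,B)\le\dist(A-m_A,B-m_B)+|m_A|+|m_B|\le C\sqrt p.
\]
This proves (b).\vspace{0.1in}

\textit{Step 3: moments.}
Let $M$ be a median of $f(X)$. Applying (b) to level sets of $f$, and then (P2), we get
\[
 \mu\bigl(|f-M|>C(q/p)\sigma_p\bigr)\le2e^{-q}\qquad\text{for all }q\ge p.
\]
Integration gives $\|f(X)-M\|_p\le C\sigma_p$, and (a) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For $\alpha\ge1$, the $\psi_\alpha$ norm is comparable to $\sup_{p\ge1}p^{-1/\alpha}\|\cdot\|_p$, with universal constants. So (i) follows from Theorem~\ref{thm:main}(a).

For (ii), we use \citet[Theorem~1.1]{Milman10}. It states that if, under a log-concave law, the $r(x)$-neighborhood of every set of measure at least $1/2$ has measure at least $1-e^{-x}$, with $r$ continuous and increasing, then
\[
 \mu^+(A)\ge c\min\Bigl\{\frac{v\log(1/v)}{r(\log(1/v))},\ \frac1{r(\log4)}\Bigr\},\qquad v=\mu(A)\le1/2.
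\]
By Theorem~\ref{thm:main}(b), we may take $r(x)=C\sigma_{1+x}$. By (P2), the first term in the minimum is at most a universal multiple of the second.
\end{proof}

\appendix

\section{Identities Along the Heat Flow}

\begin{proof}[Proof of Lemma~\ref{lem:heat}]
Compact support gives Gaussian tails and bounded derivatives of $h$, which justify the calculations below. The bound $\sH\le H(\pi|\nu)$ is data processing, and $\sH'=-\sJ/2$ is de Bruijn's identity. The heat equation gives
\[
 \partial_sh=\tfrac12\Delta h+(\nabla h)(h-\nabla V)-(\nabla^2V)h.
\]
Under $\pi_s$, a smooth function $\psi$ of $(s,y)$ satisfies
\[
 \frac d{ds}\E\psi=\E\bigl[\partial_s\psi+\tfrac12\Delta\psi\bigr],\qquad
 \E\bigl[\Delta\psi+\ip{h-\nabla V}{\nabla\psi}\bigr]=0.
\]
Taking $\psi=h_i$ and $\psi=|h|^2$, we obtain
\[
 (\E h)'=-\E(\nabla^2V)h,\qquad\sJ'=-\|\nabla h\|^2-2\E\ip{(\nabla^2V)h}h\le0.
\]
With \eqref{eq:posterior}, these identities give convexity of $\sH$ and \eqref{eq:variance-flow}.

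Suppose that the barycenters agree. Each posterior mean differs from the common barycenter by $O((1+|y|)/s)$, with a constant depending on the supports. Thus $\sJ(s)=O(s^{-3})$. Convexity of relative entropy gives $\sH(s)=O(1/s)$, so integrating $\sH'=-\sJ/2$ yields $\sH(s)=O(s^{-2})$. For large $s$, we have $\nabla^2V\succeq I/(2s)$. Talagrand's inequality then gives $W_2^2(\pi_s,\nu_s)\le4s\sH(s)\to0$.

As in \citet{KP}, the laws $\pi_s$ and $\nu_s$ are transported by the vector fields $(\nabla V-h)/2$ and $\nabla V/2$. These are globally Lipschitz on compact intervals of positive times. Couple the two laws optimally at a large time and run both flows backward. The difference $D_s$ of the trajectories has mean zero, and convexity of $V$ gives
\[
 \frac d{ds}\|D_s\|^2\ge-\E\ip h{D_s}\ge-\sqrt{\sV(s)}\,\|D_s\|.
\]
Letting the terminal time tend to infinity proves the first inequality in \eqref{eq:centered}. The second is (P3) with $\pi^1=\nu_s$, since the optimal displacement has mean zero.
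\end{proof}

\section{Existence of the Entropy Projection}

\begin{proof}[Proof of Lemma~\ref{lem:projection}]
Let $m$ be the prescribed barycenter. If none is prescribed, take $\theta=0$ throughout. For $c_1,\dots,c_l\ge0$, put
\[
 \Psi(c,\theta)=-\log\int\exp\Bigl(\ip\theta{x-m}-\sum_jc_j\psi_j(x)\Bigr)d\nu(x).
\]
The Gibbs inequality gives $\Psi\le H(\pi^0|\nu)+\sum_jc_j\int\psi_j\,d\pi^0$, so $c$ is bounded on $\{\Psi\ge0\}$. Since $\pi^0\ll\nu$, the point $m$ is interior to the support of $\nu$, and $\theta$ is bounded there as well. Hence $\Psi$ has a maximizer.

Let $\tilde\nu$ be the law whose density with respect to $\nu$ is proportional to the integrand at this maximizer. It is log-concave. The first-order conditions say that $\tilde\nu\in\mathcal P$ and $c_j\int\psi_j\,d\tilde\nu=0$ for all $j$. Thus $H(\tilde\nu|\nu)=\max\Psi$. For $\pi\in\mathcal P$,
\[
 H(\pi|\nu)=H(\pi|\tilde\nu)+\max\Psi-\sum_jc_j\int\psi_j\,d\pi\ge H(\pi|\tilde\nu)+H(\tilde\nu|\nu).\qedhere
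\]
\end{proof}

\end{document}
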